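\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\osc}{\mathrm{osc}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\pr}{\partial}

\title[Burnett's Conjecture in the Energy Class]{Failure of Burnett's Conjecture in the Energy Class in Four Dimensions}
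\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth vacuum spacetimes of dimension $3+1$ that converge, in a H\"older norm and weakly in $H^1_{\mathrm{loc}}$, to a smooth spacetime that does not solve the Einstein--massless Vlasov system for any measure-valued Vlasov field. The limit contains two streams of radiation that exchange momentum directly. Thus Burnett's conjecture becomes false once concentration is allowed, which settles the forward half of a problem of Luk and Rodnianski. The main analytic step is a reverse Burnett theorem for translation-invariant twisting null dust, with no smallness assumption and no restriction on conjugate points.
\end{abstract}
\maketitle

\section{Introduction}

A limit of vacuum spacetimes need not be vacuum. Burnett conjectured that the matter created in the limit is a collisionless gas of massless particles, provided that the metrics converge locally uniformly and their first derivatives stay bounded \cite{Burnett,HLSurvey}. Since, schematically,
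\[
  \Ric_g=\pr(g^{-1}\pr g)+(g^{-1}\pr g)^2,
\]
the natural measure of the backreaction is the $L^2$-norm of $\pr g$. An $L^2$-bound permits concentration as well as oscillation. The conjecture is stated under this weaker hypothesis in \cite[Section~1.1]{TouatiReverse}. Luk and Rodnianski posed it as \cite[Problem~1.5]{LR} and proved it for spacetimes that are regular along the spheres of a double null foliation. We show that it is false in general.

\begin{definition}\label{def:vlasov}
A smooth Lorentzian metric $g$ on an open set $M\subset\R^4$ \emph{solves the Einstein--massless Vlasov system} if there is a nonnegative Radon measure $\mu$ on the bundle of null covectors of Euclidean length one such that
\[
  \int_M\psi\Ric_g\,d\mathrm{vol}_g=\int\psi\,\xi\otimes\xi\,d\mu,\qquad
  \int\{g^{-1}(\xi,\xi),a\}\,d\mu=0.
\]
Here $\psi\in C_c^\infty(M)$ is arbitrary, and $a$ is any smooth function on $T^*M\setminus0$ that is positively homogeneous of degree one and compactly supported in the base.
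\end{definition}

This is the formulation of Huneau and Luk \cite{HLWave}. It includes classical solutions and superpositions of null dusts.

\begin{theorem}\label{thm:main}
There are open intervals $J,I$, an exponent $\alpha>0$, and smooth Lorentzian metrics $g_i$ and $g$ on $M=J\times I\times\R^2$ such that
\[
  \Ric_{g_i}=0,\qquad g_i\longrightarrow g\ \text{ in }C^{0,\alpha}(M),\qquad
  \pr g_i\rightharpoonup\pr g\ \text{ in }L^2_{\mathrm{loc}}(M),
\]
while $g$ solves the Einstein--massless Vlasov system on no nonempty open subset of $M$. The limit satisfies
\begin{equation}\label{eq:two-streams}
  \Ric_g=\rho_+K_+^\flat\otimes K_+^\flat+\rho_-K_-^\flat\otimes K_-^\flat,\qquad\rho_\pm>0,
\end{equation}
where $K_\pm$ are independent null vector fields and $\nabla_{K_\pm}K_\pm$ is nowhere parallel to $K_\pm$.
\end{theorem}

The tensor \eqref{eq:two-streams} is trace-free and satisfies the weak energy condition, as in the theorem of Green and Wald \cite{GW}. What fails is the transport equation. The energy of the metrics $g_i$ concentrates on sets of small measure, so there is no conflict with the conjecture under Burnett's $L^\infty$-bound.

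The vacuum metrics come from a second theorem, which goes in the direction of the reverse Burnett conjecture. For $\ell>0$ and $0<4T<x_*$, set
\[
  \DD:=\{0\leq t\leq T,\ 2t\leq x\leq x_*-2t\}\times(\R/\ell\Z)_y\times(\R/\Z)_z.
\]

\begin{definition}\label{def:dust}
A \emph{twisting dust spacetime} is a $z$-invariant Lorentzian metric $g_0$ on $\DD$ for which $dt$ and $dt\pm\frac12dx$ are timelike and
\[
  \Ric_{g_0}=\rho\,\theta\otimes\theta,
\]
where $\rho\geq0$ is supported in the relative interiors of finitely many disjoint closed tubes that avoid the lateral boundary. Each tube has coordinates $(t,x^1,x^2,x^3)\in[0,T]\times\mathbb A\times\R/\Z$, where $\mathbb A\subset\R\times\R/\Z$ is a compact domain and $x^1,x^2,x^3-z$ are independent of $z$. In these coordinates
\[
  \theta=dx^3+x^1dx^2,\qquad L:=\theta^\sharp\ \text{ is a multiple of }\pr_t.
\]
The spacetime is of class $C^k$ if $g_0$, $\sqrt\rho$, the coordinates, and $\pr\mathbb A$ are.
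\end{definition}

Since $\theta(L)=0$ and $\iota_Ld\theta=0$, the field $L$ is null and geodesic, and the Bianchi identity gives $\dv(\rho L)=0$. Since $\theta\wedge d\theta\neq0$, the rays are not the generators of a family of null hypersurfaces.

\begin{theorem}\label{thm:dust}
There is an integer $k_0$ with the following property. Let $g_0$ be a twisting dust spacetime of class $C^{k_0}$, and let $K$ be a compact subset of the interior of $\DD$. For small $\delta$ with $\delta^{-1}\in\mathbb N$, there are smooth vacuum metrics $g_\delta$ near $K$ that are bounded in $W^{1,\infty}$, converge uniformly to $g_0$, and satisfy
\begin{equation}\label{eq:energy}
  \limsup_{\delta\to0}\int_K|\pr(g_\delta-g_0)|^2\leq C\int_K\rho\,|\theta|^2.
\end{equation}
The norms are Euclidean in $(t,x,y,z)$, and $C$ depends only on pointwise bounds for $g_0$, $g_0^{-1}$, and $1/g_0^{tt}$.
\end{theorem}

Let us compare these statements with earlier work. Under assumptions that exclude concentration, the forward conjecture was proved in $\mathbb U(1)$ symmetry by Huneau and Luk \cite{HLTrilinear} and by Guerra and Teixeira da Costa \cite{GTC}, and in generalized wave coordinates by Huneau and Luk \cite{HLWave}. The result closest to Theorem~\ref{thm:main} is the positive theorem of Luk and Rodnianski \cite{LR}. Their sequences also converge only in $C^0$ and weakly in $H^1$, and their limits also contain two null streams, but angular regularity forces the streams to be geodesic. For time-symmetric initial data, Wan \cite{Wan} showed that every smooth uniform limit of scalar-flat metrics is already a limit with locally bounded first derivatives. So concentration produces no new smooth limits for that constraint equation.

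In the reverse direction, the formal expansions of Choquet-Bruhat \cite{CB} were followed by the exact constructions of \cite{HLBackreaction,LR,TouatiOptics,TouatiReverse}. All of them use waves that oscillate across the level sets of smooth optical functions, and going beyond caustics is listed as \cite[Problem~8.8]{HLSurvey}. A twisting congruence can stay regular along rays with any number of conjugate points, and Theorem~\ref{thm:dust} covers such rays.

The proof of Theorem~\ref{thm:main} has two parts. Sections~\ref{sec:limit} and~\ref{sec:beams} construct $g$ and approximate it by twisting dust. The mechanism is the attraction between antiparallel beams of radiation, found by Tolman, Ehrenfest, and Podolsky \cite{TEP} and used in Wheeler's geons \cite{Wheeler}. In the metric $g$, rays moving in the directions $+z$ and $-z$ are pulled sideways in opposite directions. We place pairs of thin antiparallel beams on a lattice of spacing $\ell$. The beams have line density of order $\ell^2$, and partners are at distance $\ell^2$. Their attraction is then of order one and cancels the ambient pull, although it leaves no trace in the limiting metric. Each beam sits at a saddle point of its potential and is made of the Lyapunov family of periodic orbits around this point.

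These rays are strongly focused, so the known reverse theorems do not apply to them. Sections~\ref{sec:linear}--\ref{sec:exact} prove Theorem~\ref{thm:dust}. We replace the phase circle of geometric optics by the Heisenberg nilmanifold, whose contact form matches $\theta$. The transport equation then becomes a Schr\"odinger equation with a quadratic Hamiltonian, which never forms singularities. The resulting wave can be viewed as a lattice of Gaussian beams \cite{Ralston}; fast variables in the Heisenberg group were used for homogenization in \cite{BMT}. To correct the approximate solution, we subtract its modulations from the unknown, in the spirit of Alinhac \cite{Alinhac}. The derivative lost in doing so is recovered as in Glassey and Strauss \cite{GS}, because the rays are timelike in the quotient by $\pr_z$.

The exponent $\alpha$ obtained here is small. We do not know whether Theorem~\ref{thm:main} holds for every $\alpha<1$, nor whether Theorem~\ref{thm:dust} holds for overlapping tubes.

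\section{The limiting spacetime}\label{sec:limit}

Let $u=(c_+,c_-,w,\kappa)$ and $A^t,A^z$ be functions of $(x,y)$, with $c_\pm>0$. Set
\[
  W:=e^w,\qquad\nu:=c_++c_-,\qquad\vartheta^t:=dt+A^tdy,\qquad\vartheta^z:=dz+A^zdy,
\]
and consider the metric
\begin{equation}\label{eq:ansatz}
  \frac{2W}{\nu}(\vartheta^z-c_+\vartheta^t)(\vartheta^z+c_-\vartheta^t)+e^{2\kappa}(dx^2+dy^2).
\end{equation}
Write the first term as $G_{ab}\vartheta^a\vartheta^b$, with $a,b\in\{t,z\}$, so that $\det G=-W^2$. The fields $K_\pm:=\pr_t\pm c_\pm\pr_z$ are null and $G(K_+,K_-)=-W\nu$. We call $e_x:=\pr_x$ and $e_y:=\pr_y-A^a\pr_a$ horizontal. Define
\[
  \omega_a:=We^{-2\kappa}G_{ab}\,\pr_xA^b,\qquad\omega_\pm:=\omega_t\pm c_\pm\omega_z.
\]
We normalize $A^a=0$ at $x=0$, so that $(u,\omega)$ determines the metric. In this section and the next, $\nabla$ and $\Delta$ applied to functions are the flat operators in $(x,y)$. Define $N(u,\nabla u,\omega_+,\omega_-)\in\R^4$ by
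\begin{align*}
  N_\pm&:=-\nabla w\cdot\nabla c_\pm+\frac{2|\nabla c_\pm|^2}{\nu}-\frac{e^{2\kappa}\omega_\pm^2}{2W^3},\qquad
  N_w:=-|\nabla w|^2-\frac{e^{2\kappa}\omega_+\omega_-}{W^3\nu},\\
  N_\kappa&:=\frac{|\nabla w|^2}{4}-\frac{\nabla c_+\cdot\nabla c_-}{\nu^2}+\frac{3e^{2\kappa}\omega_+\omega_-}{2W^3\nu}.
\end{align*}
For a trace-free symmetric tensor $\mathsf T$ independent of $(t,z)$, define $S(\mathsf T)\in\R^4$ by
\[
  S_\pm:=e^{2\kappa}W^{-1}\mathsf T(K_\pm,K_\pm),\qquad S_w=-S_\kappa:=\mathsf T(e_x,e_x)+\mathsf T(e_y,e_y).
\]

\begin{lemma}\label{lem:reduction}
The tensor $E:=\Ric-\mathsf T$ is horizontal and trace-free if
\begin{equation}\label{eq:reduced}
  \Delta u=N+S(\mathsf T),\qquad d\omega_a=2W\bigl(\mathsf T(\pr_a,e_x)\,dy-\mathsf T(\pr_a,e_y)\,dx\bigr).
\end{equation}
If also $\dv\mathsf T=0$, then $W(E_{xx}-E_{yy}-2iE_{xy})$ is holomorphic in $x+iy$. Wherever $\Delta w=N_w$, we have $\Ric(e_x,e_x)-\Ric(e_y,e_y)=2(w_{yy}+Z)$, where
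\[
  Z:=\kappa_xw_x-\kappa_yw_y-\frac{N_w}2-\frac{w_x^2-w_y^2}4-\frac{\pr_xc_+\pr_xc_--\pr_yc_+\pr_yc_-}{\nu^2}.
\]
\end{lemma}

\begin{proof}
The Kaluza--Klein formulas for \eqref{eq:ansatz} are
\begin{align*}
  \Ric_{ab}&=-\frac{e^{-2\kappa}}{2W}\bigl(G\,\dv(WG^{-1}\nabla G)\bigr)_{ab}+\frac{\omega_a\omega_b}{2W^2},\\
  \Ric(\pr_a,e_x)&=\frac{\pr_y\omega_a}{2W},\qquad\Ric(\pr_a,e_y)=-\frac{\pr_x\omega_a}{2W},\\
  \Ric(e_i,e_j)&=-\Bigl(\Delta\kappa+\frac{e^{2\kappa}G^{ab}\omega_a\omega_b}{2W^2}\Bigr)\delta_{ij}-\operatorname{Hess}_{ij}w-\tfrac14\tr(G^{-1}\pr_iG\,G^{-1}\pr_jG),
\end{align*}
where the Hessian is that of $e^{2\kappa}(dx^2+dy^2)$. Substitute
\begin{gather*}
  \tr(G^{-1}dG)^2=2\,dw^2+\frac{8\,dc_+dc_-}{\nu^2},\qquad G^{ab}\omega_a\omega_b=-\frac{2\omega_+\omega_-}{W\nu},\\
  \bigl(G\,\dv(WG^{-1}\nabla G)\bigr)(K_\pm,K_\pm)=-2W^2\Bigl(\Delta c_\pm+\nabla w\cdot\nabla c_\pm-\frac{2|\nabla c_\pm|^2}{\nu}\Bigr).
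\end{gather*}
This gives the first and last assertions. If $\dv\mathsf T=0$, the Bianchi identity says that $WE$ is trace-free and divergence-free on the $(x,y)$-surface, which is the second assertion.
\end{proof}

Let $x_*>0$ be a small absolute constant, and put $I:=(x_*/3,2x_*/3)$. Let $u^0(x)$ solve
\begin{equation}\label{eq:ode}
  u''=N(u,u',1,1)+2\pi\mathbf 1_I\,(c_+',-c_-',0,0)\quad\text{on }[0,x_*],
\end{equation}
with $u(0)=(1,1,0,0)$ and $u'(0)=(1,-1,1,-\frac34)$. Let $g$ be the metric determined by $u^0$ and $(\omega_t,\omega_z)=(1,0)$. For small $x_*$, it is uniformly close to the Minkowski metric, and $\frac12\leq\pm c_\pm'\leq2$. It is smooth for $x\in I$. The initial values give $Z(0)=0$. Differentiating with \eqref{eq:ode} gives $(WZ)'=0$, since the two source terms cancel in $(c_+'c_-')'$. Hence $Z\equiv0$ for $u^0$.

\begin{proposition}\label{prop:limit}
For $x\in I$, the metric $g$ has all the properties of the limit stated in Theorem~\ref{thm:main}.
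\end{proposition}

\begin{proof}
By Lemma~\ref{lem:reduction} and the formulas in its proof, the only nonzero components of $\Ric_g$ in the frame $K_\pm,e_x,e_y$ are $\Ric(K_\pm,K_\pm)=2\pi We^{-2\kappa}|c_\pm'|$. This is \eqref{eq:two-streams}. Moreover,
\begin{equation}\label{eq:force}
  (\pr_xg)(K_\pm,K_\pm)=-2Wc_\pm'\neq0,
\end{equation}
so $\nabla_{K_\pm}K_\pm=We^{-2\kappa}c_\pm'\,\pr_x$.

Suppose that $\mu$ is as in Definition~\ref{def:vlasov} on some open set. Since $\Ric$ vanishes on $e_x$ and $e_y$, the measure $\mu$ is supported on multiples of $K_\pm^\flat$, where $\xi_x=0$. Let $H:=g^{-1}(\xi,\xi)$ and $a:=\psi\,\xi_x\,\pr_xH/|\xi|^2$. The transport equation gives $\int\psi\,(\pr_xH)^2d\mu=0$. By \eqref{eq:force}, $\pr_xH\neq0$ on the support of $\mu$. Thus $\mu=0$, which contradicts $\Ric_g\neq0$.
\end{proof}

\section{Lattices of bound beams}\label{sec:beams}

\begin{proposition}\label{prop:beams}
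For every $k\geq3$, there are $\alpha\in(0,1)$ and, for all small $\ell$, twisting dust spacetimes $g_\ell$ of class $C^k$, with $T=x_*/8$ and $y$-period $\ell$, such that, after lifting $y$ and $z$ to $\R$,
\[
  g_\ell\longrightarrow g\ \text{ in }C^{0,\alpha}\text{ and in }H^1_{\mathrm{loc}},\qquad
  \rho_\ell|\theta_\ell|^2\ \text{ is bounded in }L^1_{\mathrm{loc}}.
\]
\end{proposition}

We work on $\Sigma:=[0,x_*]\times\R/\ell\Z$, with the parameters
\[
  \varepsilon:=\ell^2,\qquad\eta:=\ell^{1/2},\qquad\Lambda:=\log(1/\ell),\qquad r:=\ell^{m_0},
\]
where $m_0$ is large depending on $k$. The exponents in $\ell^{-C}$ and $\Lambda^C$ depend on $k$ but not on $m_0$, and $\ell$ is small depending on both. For $x_j:=j\ell\in I$, the centers of the beams are
\[
  p_j^+:=(x_j,0),\qquad p_j^-:=(x_j+\varepsilon,0).
\]
The beam at $p_j^\pm$ will move nearly along $K_\pm$. It feels the potential $c_\pm$ and is a source for $c_\mp$. Near a center $p$, we write points as $p+r\xi$, and $[f]_k$ denotes the $C^{k,1/2}$-norm in the variable $\xi$.

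Fix a large absolute constant $C_0$. Let $\KK$ be the set of families $(\varrho_p,\sigma_p,o_p)$, indexed by the centers, of functions with values in $\R$, $\R^4$, and $\R^2$ that are even in $y$, are supported in $\{|\xi_1|\leq C_0\ell,\ |\xi_2|\leq3\}$, and satisfy, for $p=p_j^\pm$,
\begin{equation}\label{eq:K}
\begin{gathered}
  \int\varrho_p\,dx\,dy=1,\qquad0\leq r^2\varrho_p\leq C_0\ell^{-1},\qquad[r^2\varrho_p]_k\leq\ell^{-k-2},\\
  [\sigma_p]_k+[o_p]_{k+1}\leq r^{-1/4},\qquad[\sigma_{p,\pm}]_k+[o_{p,\pm}]_{k+1}\leq r.
\end{gathered}
\end{equation}
This set is convex and compact in $C^0$. At the end, $\varrho_p$ will be the shape of the beam, $\sigma_p$ the remaining source terms, and $o_p$ the pair $(\omega_+-1,\omega_--1)$.

\subsection{The field of prescribed beams}

Set
\[
  h_\pm:=\frac{\varepsilon\Lambda^2}{r+\operatorname{dist}(\cdot,\{p_j^\mp\}_j)},\qquad h:=h_++h_-,\qquad\mu^0_{p_j^\pm}:=2\pi|(c_\mp^0)'(x_j)|,
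\]
and let $\mathbf e_\pm\in\R^4$ be the coordinate vectors corresponding to $c_\pm$.

\begin{lemma}\label{lem:field}
For each element of $\KK$, there are a function $u$, even in $y$, and numbers $\mu_p$, depending continuously on that element, such that
\begin{gather}
  \Delta u=N(u,\nabla u,1,1)+\sum_{p=p_j^\pm}\Bigl(\sigma_p+\varepsilon\mu_p\frac{\nu^2}{\nu^0(x_j)^2}\varrho_p\,\mathbf e_\mp\Bigr),\label{eq:field}\\
  \nabla c_\pm(p_j^\pm)=0,\label{eq:balance}\\
  w_{yy}+Z=0\ \text{ at }x=0,\qquad w_{yy}+Z\ \text{ is constant at }x=x_*,\label{eq:boundary}\\
  |\nabla(c_\pm-c_\pm^0)|\leq\eta+h_\pm,\qquad|\nabla(w-w^0)|,\ |\nabla(\kappa-\kappa^0)|,\ |\mu_p-\mu_p^0|\leq\eta,\label{eq:bounds}
\end{gather}
and $|u-u^0|\leq\eta$.
\end{lemma}

\begin{proof}
Let $\langle\cdot\rangle$ denote the mean in $y$. Let $\GG F$ solve $\Delta\GG F=F$, where $\langle\GG F\rangle$ has zero Cauchy data at $x=0$ and $\GG F-\langle\GG F\rangle$ vanishes on $\pr\Sigma$. The Green function of the infinite cylinder is $\frac1{2\pi}\log|2\sinh(\pi(x+iy)/\ell)|$. Reflection shows that the kernel of $\nabla\GG$ is
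\[
  \ell^{-1}\mathbf 1_{\{x(q')<x(q)\}}\pr_x+O\bigl(e^{-|q-q'|/\ell}|q-q'|^{-1}\bigr).
\]
Away from $\pr\Sigma$ and for $|q-q'|\leq\ell/2$, it equals $\frac1{2\pi}\nabla\log|q-q'|+O(\ell^{-1})$. Integration gives
\begin{equation}\label{eq:green}
  |\nabla\GG F|\leq
  \begin{cases}
    Cx_*&\text{if }|F|\leq1,\\
    \ell\Lambda^C&\text{if }|F|\leq h+h_+h_-+\sum|\sigma_p|,\\
    \varepsilon\Lambda^C(1+h_\pm)&\text{if }|F|\leq h_\pm^2.
  \end{cases}
\end{equation}
Here we used $h_+h_-\leq2\Lambda^2h$. The support and size of $\varrho_p$ also give
\begin{equation}\label{eq:one-beam}
  \int\frac{\varrho_p(q')}{|q-q'|}\,dq'\leq\frac{C\Lambda}{r+|q-p|}.
\end{equation}

Consider pairs $(f,\mu-\mu^0)$, where $f=u-u^0\in C^1(\Sigma)$ is even and, at $x=0$, the means of $f$ and of the first three components of $\pr_xf$ vanish. Use the norm whose unit ball is \eqref{eq:bounds}. On this ball, integration of the gradient gives $|f|\leq Cx_*\eta$. We define a map $(u,\mu)\mapsto(\tilde u,\tilde\mu)$. The function $\tilde u-u^0$ is the sum of
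\begin{itemize}
\item $\GG$ applied to the right side of \eqref{eq:field} minus $(u^0)''$;
\item in the $w$-component, the harmonic function of zero $y$-mean whose boundary values solve $w_{yy}=\langle Z\rangle-Z$;
\item in the $\kappa$-component, the function $x\,\langle\pr_xf_\kappa-Z\rangle|_{x=0}$.
\end{itemize}
The new masses are $\tilde\mu_{p_j^\mp}:=\mu_{p_j^\mp}\pm2\pi\,\pr_x\tilde c_\pm(p_j^\pm)$.

On $\pr\Sigma$ we have $Z=O(\eta)$, so the second term has gradient $O(\ell\eta)$. Since $(w^0)'(0)=1$, the part of $\langle Z\rangle|_{x=0}$ that is linear in $f$ is $\langle\pr_xf_\kappa\rangle$. Hence the third term has gradient $O(\eta^2)$. The difference of $N$ at $u$ and at $u^0$ is $O(\eta+h+h_\pm^2)$ in the components $c_\pm$ and $O(\eta+h+h_+h_-)$ in the others, so \eqref{eq:green} applies to it.

It remains to compare the beams with the source in \eqref{eq:ode}. The first term of the kernel produces a Riemann sum, with error $O(\ell+x_*\eta)$. By \eqref{eq:one-beam}, the second contributes $O(\ell+h_\pm/\Lambda)$ to $\nabla\tilde c_\pm$. Thus $\tilde u-u^0$ has norm at most $Cx_*+o(1)$. On $B(p_j^\pm,\varepsilon/2)$, we isolate the logarithmic part of the field of the partner and obtain
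\begin{equation}\label{eq:partner}
  \nabla\tilde c_\pm=(c^0_\pm)'(x_j)\pr_x+\frac{\varepsilon\mu_{p_j^\mp}}{2\pi}\nabla\log|\cdot-p_j^\mp|+O\bigl((x_*+o(1))\eta\bigr).
\end{equation}
At $p_j^\pm$, the middle term is $\mp\mu_{p_j^\mp}\pr_x/2\pi$. It cancels the old mass in the definition of $\tilde\mu$, so $|\tilde\mu-\mu^0|\leq(Cx_*+o(1))\eta$.

All these terms depend smoothly on $(u,\nabla u,\mu)$, and the same bounds applied to differences give the Lipschitz constant $Cx_*+o(1)$. The constant multiplying $x_*$ is absolute. For small $x_*$, the map is therefore a contraction of the unit ball. Its fixed point satisfies \eqref{eq:field}--\eqref{eq:bounds}, where $\pr_yc_\pm(p_j^\pm)=0$ by evenness. Near $\pr\Sigma$, the $W^{2,p}$-estimates give $u\in C^{1,1/2}$, and then the Schauder estimates give $w\in C^{2,1/2}$; see \cite[Chapters~6 and~9]{GT}.
\end{proof}

We describe the next two steps at a center $p=p_j^+$. The centers $p_j^-$ are treated by reflecting $z$, which exchanges $c_+$ and $c_-$.

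\begin{lemma}\label{lem:saddle}
The Hessian of $c_+$ at $p$ is diagonal and equals
\[
  \varepsilon^{-1}|(c_+^0)'(x_j)|\bigl(\operatorname{diag}(-1,1)+o(1)\bigr).
\]
On $\{|\xi|\leq4\}$, the functions
\[
  \hat c:=\frac{c_+-c_+(p)}{r^2},\qquad\hat w:=\frac{w-w(p)}r,\qquad\hat\kappa:=\frac{\kappa-\kappa(p)}r,\qquad c_-
\]
have norm $[\cdot]_{k+2}\leq\ell^{-C}$, and $[\hat c-\frac12\nabla^2c_+(p)(\xi,\xi)]_{k+2}\leq r^{1/2}\ell^{-C}$.
\end{lemma}

\begin{proof}
On $B(p,\varepsilon/2)$, we have $|\nabla c_+|\leq C\Lambda^2$, hence $|\Delta c_+|\leq C\Lambda^4$, and $\Delta w$ is bounded in $L^4$. Thus $\nabla c_+$ and $\nabla w$ are $O(\ell^{-C})$ in $C^{1/2}(B(p,\varepsilon/4))$. By \eqref{eq:balance}, $|\nabla c_+|^2\leq\ell^{-C}|q-p|$, while $|\nabla\nu|\leq C/|q-p|$. It follows that $|\nabla c_+|^2/\nu$, and therefore $\Delta c_+$, is $O(\ell^{-C})$ in $C^{1/2}$. Hence
\begin{equation}\label{eq:C2half}
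  \|c_+\|_{C^{2,1/2}(B(p,\varepsilon/8))}\leq\ell^{-C}.
\end{equation}
Let $R$ be $c_+$ minus the linear and logarithmic functions in \eqref{eq:partner}. For $0<s<\varepsilon/16$, Green's representation gives
\[
  |\nabla^2R(p)|\leq C\bigl(\varepsilon^{-1}\|\nabla R\|_\infty+\|\Delta R\|_\infty\log(\varepsilon/s)+s^{1/2}\|\Delta R\|_{C^{1/2}}\bigr).
\]
Taking $s$ to be a large power of $\ell$, we find $\nabla^2R(p)=O(\eta/\varepsilon+\Lambda^5)$. Together with evenness, this gives the Hessian.

By \eqref{eq:bounds} and \eqref{eq:C2half}, the four functions are $O(\ell^{-C})$ in $C^1(\{|\xi|\leq8\})$. In the variable $\xi$, equation \eqref{eq:field} expresses their Laplacians as smooth functions of their values and gradients and of $r^2\varrho_p$, $r\sigma_p$, and $\sigma_{p,+}$, with no negative power of $r$. Schauder estimates give the bounds in $[\cdot]_{k+2}$. In particular,
\[
  \Delta_\xi\hat c=-r\nabla_\xi\hat w\cdot\nabla_\xi\hat c+\frac{2r^2|\nabla_\xi\hat c|^2}\nu-\frac{e^{2\kappa}}{2W^3}+\sigma_{p,+}
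\]
is constant up to $O(r\ell^{-C})$ in $[\cdot]_k$. By \eqref{eq:C2half}, $\hat c$ differs from its quadratic Taylor polynomial by $O(r^{1/2}\ell^{-C})$ in $C^2$. One more Schauder estimate completes the proof.
\end{proof}

\subsection{Beams in a prescribed field}

Consider a null geodesic of \eqref{eq:ansatz} with momentum
\begin{equation}\label{eq:theta}
  \theta=\vartheta^z-v\,\vartheta^t+P_x\,dx+P_y\,dy.
\end{equation}
The number $v$ is conserved. Multiplying the Hamiltonian by $e^{2\kappa}$ only changes the parameter. With the new parameter $\tau$, Hamilton's equations become $(\dot x,\dot y)=P$ and
\begin{equation}\label{eq:orbit}
  \ddot x=U_x+B\dot y,\qquad\ddot y=U_y-B\dot x,\qquad\dot x^2+\dot y^2=2U,
\end{equation}
where
\[
  U:=\frac{e^{2\kappa}(v-c_+)(v+c_-)}{W\nu},\qquad B:=\frac{e^{2\kappa}\bigl((v+c_-)\omega_++(v-c_+)\omega_-\bigr)}{W^2\nu}.
\]
We use these formulas with $u$ from Lemma~\ref{lem:field} and $\omega_\pm:=1+o_{p,\pm}$. Put $v=c_+(p)+r^2e$, with $|e|\leq C/\varepsilon$. By Lemma~\ref{lem:saddle} and \eqref{eq:K},
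\[
  r^{-2}U=a_0e+\tfrac12\lambda_1\xi_1^2-\tfrac12\lambda_2\xi_2^2,\qquad B=B_0,
\]
up to errors $O(r^{1/2}\ell^{-C})$ in $C^{k+2,1/2}$ and $C^{k+1,1/2}$, respectively, as functions of $(\xi,e)$. The positive constants $a_0$, $B_0$, $\varepsilon\lambda_1$, and $\varepsilon\lambda_2$ are comparable to $1$.

Without the errors, \eqref{eq:orbit} is linear. Let $\Omega>0$ and $\beta$ be defined by
\[
  (\Omega^2-\lambda_2)(\Omega^2+\lambda_1)=B_0^2\Omega^2,\qquad\beta:=\frac{B_0\Omega}{\Omega^2+\lambda_1}.
\]
Then $\Omega\simeq\ell^{-1}$ and $\beta\simeq\ell$, and the linear system has the periodic solutions
\[
  \xi=s(\beta\sin\Omega\tau,\cos\Omega\tau),\qquad e=e(s):=\frac{s^2(\lambda_2+\beta^2\Omega^2)}{2a_0},\qquad1\leq s\leq2.
\]
They are nested ellipses because $B_0\neq0$, which is why $g$ was chosen with $\omega\neq0$. The other two exponents of the linear system are $\pm\sqrt{\lambda_1\lambda_2}/\Omega$. Thus each orbit is hyperbolic within its energy level, with multipliers bounded and bounded away from $1$.

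For large $m_0$, the implicit function theorem for the return map gives a nearby periodic solution of \eqref{eq:orbit} with $e=e(s)$, unique up to translation in $\tau$. Parameterize it by an angle $\psi$ proportional to $\tau$. All constants in this argument are powers of $\ell$, so the orbits are given by
\begin{equation}\label{eq:annulus}
  \Phi(s,\psi)=s(\beta\sin\psi,\cos\psi)+O(r^{1/2}\ell^{-C})\quad\text{in }C^{k+1,1/2},
\end{equation}
and their velocities obey the corresponding estimate. Hence they foliate an annulus, on which $v$ and $P$ are functions with
\begin{equation}\label{eq:small}
  [v-c_+]_{k+1}\leq r^2\ell^{-C},\qquad[P]_{k+1}\leq r\ell^{-C}.
\end{equation}
By uniqueness, each orbit is invariant under $(y,\tau)\mapsto(-y,-\tau)$.

Fix a nonzero $\chi\in C_c^\infty((1,2))$ with $\chi\geq0$. Define $\rho$ by requiring that $W\rho\,dx\,dy$ be a constant multiple of $\chi(s)^2ds\,d\psi$ and that
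\[
  \tilde\varrho_p:=\frac{\nu^0(x_j)^2e^{2\kappa}}{\varepsilon\mu_pW}\,\rho
\]
have integral one. This measure is invariant under the flow. In fact,
\[
  2W\rho\,(P_x\,dy-P_y\,dx)=n(s)\,ds,\qquad|n|\leq C\varepsilon\Omega\leq C\ell.
\]
On the annulus, set
\begin{equation}\label{eq:omega}
  (\tilde\omega_t,\tilde\omega_z):=(1,0)-\int_s^2n(s')\,(-v(s'),1)\,ds',
\end{equation}
and extend this pair by constants inside and outside. Finally, define
\begin{align*}
  \tilde o_{p,\pm}&:=\tilde\omega_t\pm c_\pm\tilde\omega_z-1,\\
  \tilde\sigma_p&:=N(u,\nabla u,1+\tilde o_{p,+},1+\tilde o_{p,-})-N(u,\nabla u,1,1)+S-\varepsilon\mu_p\frac{\nu^2}{\nu^0(x_j)^2}\tilde\varrho_p\,\mathbf e_-,
\end{align*}
where $S=S(\rho\,\theta\otimes\theta)$ has components
\[
  S_+=\frac{e^{2\kappa}\rho}W(v-c_+)^2,\qquad S_-=\frac{e^{2\kappa}\rho}W(\nu+v-c_+)^2,\qquad S_w=-S_\kappa=\rho|P|^2.
\]

\subsection{The self-consistent solution}

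\begin{proof}[Proof of Proposition~\ref{prop:beams}]
By \eqref{eq:annulus}, the function $r^2\tilde\varrho_p$ is within $O(r^{1/2}\ell^{-C})$, in $[\cdot]_k$, of a fixed bump function of $(\xi_1/\beta,\xi_2)$ divided by $\beta$. It therefore satisfies the first line of \eqref{eq:K}, and all supports lie in the required rectangle. The term $\nu^2$ in $S_-$ cancels the last term of $\tilde\sigma_p$. Using \eqref{eq:small} and $[\rho]_k\leq r^{-2}\ell^{-C}$, we obtain
\[
  [\tilde\sigma_p]_k+[\tilde o_p]_{k+1}\leq\ell^{-C},\qquad[\tilde\sigma_{p,+}]_k+[\tilde o_{p,+}]_{k+1}\leq r^2\ell^{-C}.
\]
For large $m_0$, we have thus defined a map $\KK\to\KK$. It is continuous in $C^0$, by interpolation with the uniform H\"older bounds. Schauder's theorem gives a fixed point.

Let $g_\ell$ be the metric determined by $u$ and $\omega:=\tilde\omega$ at the fixed point. The orbits are now projections of null geodesics of $g_\ell$, and $\dv(\rho\,\theta^\sharp)=0$. Hence $\mathsf T:=\rho\,\theta\otimes\theta$ is divergence-free. Equations \eqref{eq:field} and \eqref{eq:omega} are exactly \eqref{eq:reduced}. Let $H$ be the holomorphic function of Lemma~\ref{lem:reduction}. By \eqref{eq:boundary}, $\operatorname{Re}H$ vanishes at $x=0$ and is a constant multiple of $W$ at $x=x_*$. The $y$-mean of $H$ is independent of $x$, so this multiple is zero. Thus $H$ is an imaginary constant. Since $E_{xy}$ is odd in $y$, we conclude that $H=0$ and $\Ric_{g_\ell}=\rho\,\theta\otimes\theta$.

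We next find the coordinates of Definition~\ref{def:dust}. Changing the sign of $\theta$ if necessary, we have $\theta(\pr_z)=1$. The closed form $d\theta$ is annihilated by $\pr_z$ and by the rays, and $\iota_{\pr_t}d\theta=\pm dv\neq0$. It is therefore the pullback, along the rays, of an area form on the annulus at $t=0$. On this annulus, set $x^2:=\psi/2\pi$ and integrate in $s$ to write the area form as $dx^1\wedge dx^2$. Extend $x^1,x^2$ as constants along the rays. After adding a constant to $x^1$, the closed form $\theta-dz-x^1dx^2$ is exact, and this defines $x^3$.

It remains to prove convergence. The mean of $h^2$ over $\Sigma$ is $O(\varepsilon\Lambda^C)$, so $u\to u^0$ in $H^1_{\mathrm{loc}}$. We have $\omega-(1,0)=O(\ell)$. Also, $\int|\pr_y\omega|\,dx$ is $O(\ell^{-C})$ and vanishes unless $|y|\leq3r$. Integrating $\pr_xA=e^{2\kappa}W^{-1}G^{-1}\omega$, we get $g_\ell\to g$ in $H^1_{\mathrm{loc}}$ and $|g_\ell-g|\leq C\ell^{1/2}$. Since $|\pr g_\ell|\leq r^{-1}$, interpolation gives convergence in $C^{0,\alpha}$ for some $\alpha>0$. Finally, $|\theta|\leq C$, each beam has $\int\rho\,dx\,dy\leq C\ell^2$, and there are $O(\ell^{-2})$ beams per unit area.
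\end{proof}

\section{Linear theory for twisting dust}\label{sec:linear}

From now on, $g_0$ is a fixed twisting dust spacetime, constants may depend on it, and the notation of Sections~\ref{sec:limit} and~\ref{sec:beams} is released. We write the argument for smooth $g_0$ and return to finite regularity in Section~\ref{sec:exact}. Indices $A,B$ range over $\{1,2\}$. Sobolev norms are taken over the slices of $\DD$, and $\pr$ includes the time derivative. A hat denotes trace reversal.

The support of $\rho$ is a union of rays. In each tube, fix a smaller closed tube containing this support in its relative interior. Call a metric $\fg$ \emph{admissible} if it is $z$-invariant, close to $g_0$, and satisfies $\fg(L,\cdot)=\theta$ on the smaller tubes. Then $L$ is null and geodesic for $\fg$ there. The matrix
\[
  \gamma^{AB}:=\fg^{-1}(dx^A,dx^B)
\]
is positive definite, since $dx^1,dx^2$ annihilate $L$ and are independent modulo $\theta$. Let $\rho[\fg]$ be the solution of $\dv_\fg(\rho[\fg]L)=0$ that equals $\rho$ at $t=0$.

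\begin{lemma}\label{lem:gain}
Let $f$ be $z$-invariant and supported in the relative interior of a tube. If $L\varphi=f$ and $\varphi|_{t=0}=0$, then
\[
  \|\pr^{\leq2}\varphi(t)\|_{H^m}\leq C_m\Bigl(\sup_{s\leq t}\|\pr^{\leq1}f(s)\|_{H^m}+\int_0^t\|\Box_{g_0}f\|_{H^m}\,ds\Bigr).
\]
On the smaller tubes, the same holds uniformly for a bounded family of admissible metrics.
\end{lemma}

\begin{proof}
After multiplying $f$ by a fixed function, we may assume $\pr_t\varphi=f$ in the tube coordinates. On $z$-invariant functions, $\Box=\mathsf A(t)-\pr_tP_1-P_2$, where $\mathsf A(t):=\gamma^{AB}\pr_A\pr_B$ and $P_1,P_2$ have order one. With Dirichlet conditions, both $\mathsf A^{-1}$ and $\pr_t\mathsf A^{-1}$ map $H^m$ to $H^{m+2}$. Integrating $f=\mathsf A^{-1}(\Box f+\pr_tP_1f+P_2f)$ gives
\[
  \varphi(t)=\bigl[\mathsf A^{-1}P_1f\bigr]_0^t+\int_0^t\bigl(\mathsf A^{-1}(\Box f+P_2f)-(\pr_s\mathsf A^{-1})P_1f\bigr)\,ds.
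\]
This bounds $\varphi$ in $H^{m+2}$. The remaining derivatives are derivatives of $f$.
\end{proof}

Let $S:=\DD\cap\{t=0\}$. In terms of a metric $\bar g$ and a momentum density $\pi$ on $S$, the vacuum constraints are
\[
  \operatorname{Scal}_{\bar g}=\frac{|\pi|^2-\frac12(\tr\pi)^2}{\det\bar g},\qquad\pr_j\pi^{ij}+\Gamma^i_{jk}\pi^{jk}=0.
\]
We deform data by
\begin{equation}\label{eq:deform}
  (\bar g,\pi^{ij})\longmapsto\bigl(e^{2v}\bar g,\ \pi^{ij}+\pr_i\Xi_j+\pr_j\Xi_i-\delta_{ij}\pr_k\Xi_k\bigr).
\end{equation}
After multiplication of the first equation by $-e^{2v}/4$, the constraints form a semilinear system for $(v,\Xi)$ with principal part $(\bar g^{ij}\pr_i\pr_jv,\ \sum_j\pr_j^2\Xi)$. Apart from its value at $(v,\Xi)=0$, this system involves only $\bar g$, $\pr\bar g$, and $\pi$.

\begin{lemma}\label{lem:right-inverse}
Let $P_n=a_n^{ij}\pr_i\pr_j+B_n^i\pr_i+C_n$ be systems on $S$ whose principal parts are diagonal, with real elliptic entries. Suppose that $a_n\to a$ uniformly, that $B_n,C_n$ converge weak-* in $L^\infty$, and that the limiting operator $P$ is elliptic with smooth coefficients. For large $n$, the operators $P_n:H^2(S)\to L^2(S)$ have uniformly bounded right inverses.
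\end{lemma}

\begin{proof}
Extend $P$ to a longer cylinder. If the assertion fails, duality gives, along a subsequence, functions $f_n$ supported in $S$ with $\|f_n\|_{L^2}=1$ and $P_n^*f_n\to0$ in $H^{-2}$. The lower-order terms are precompact in $H^{-2}$, and $(a_n-a)f_n\to0$ in $L^2$. Thus $\pr_i\pr_j(a^{ij}f_n)$ is precompact in $H^{-2}$, and $f_n$ is precompact in $L^2$ by ellipticity. A limit $f\neq0$ is compactly supported and solves $P^*f=0$, so it is smooth.

For $\phi=e^{\lambda x}$ with $\lambda$ large, each diagonal entry satisfies the Carleman estimate
\[
  \tau^3\|e^{\tau\phi}f\|_{L^2}^2+\tau\|e^{\tau\phi}\pr f\|_{L^2}^2\leq C\|e^{\tau\phi}a^{ij}\pr_i\pr_jf\|_{L^2}^2
\]
for large $\tau$; see \cite[Chapter~VIII]{Hormander}. Summing over the components and absorbing the lower-order terms gives $f=0$, a contradiction.
\end{proof}

We always apply this lemma after extending coefficients and right sides to a slightly longer cylinder. Interior estimates then give regularity up to $\pr S$.

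For a $z$-invariant symmetric tensor $b$ with $b(L,\cdot)=0$ on the smaller tubes, set
\[
  \mathcal A(b):=\frac d{ds}\Big|_{s=0}\bigl(\Ric_{g_0+sb}-\rho[g_0+sb]\,\theta\otimes\theta\bigr).
\]
For admissible $\fg$, the trace reversal of $\Ric_\fg-\rho[\fg]\theta\otimes\theta$ is divergence-free, and it vanishes at $g_0$. Hence $\dv\widehat{\mathcal A(b)}=0$.

\begin{lemma}\label{lem:linear-dust}
If $E$ is a smooth $z$-invariant symmetric tensor on $\DD$ with $\dv\widehat E=0$, then $\mathcal A(b)=E$ for some smooth $b$ as above.
\end{lemma}

\begin{proof}
Let $\zeta(x^1,x^2)$ be a cutoff in each tube that equals $1$ on the smaller tube. Given a $z$-invariant symmetric tensor $q$, solve
\[
  2L\varphi=\zeta q(L,L),\qquad[L,Y]^\flat+\iota_Yd\theta=\zeta q(L,\cdot)-d\varphi
\]
with zero initial data. Evaluating the second equation on $L$ gives $\theta(Y)=\varphi$. That equation therefore says $(\Lie_Yg_0)(L,\cdot)=\zeta q(L,\cdot)$, so $b:=q-\Lie_Yg_0$ is allowed. Let $V':=\dv\widehat q$. The linearization formula for the Ricci tensor gives
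\[
  \mathcal A(b)-\tfrac12\Lie_{V'}g_0=-\tfrac12\Box q+\mathrm{Rm}*q-\Lie_Y(\rho\,\theta\otimes\theta)+\tfrac12\rho\,(\tr b-\tr b|_{t=0})\,\theta\otimes\theta,
\]
where $\tr b|_{t=0}$ is extended along the rays.

We set the right side equal to $E$. This is a wave equation for $q$, coupled to $Y$ and $\pr Y$. By Lemma~\ref{lem:gain} and the transport equation,
\[
  \|\pr^{\leq1}Y(t)\|_{H^m}\leq C_m\Bigl(\sup_{s\leq t}\|\pr^{\leq1}q(s)\|_{H^m}+\int_0^t\|\Box q\|_{H^m}\,ds\Bigr).
\]
No derivative is lost. The energy estimate and Picard iteration therefore give a smooth solution on $\DD$ for any smooth Cauchy data.

At $t=0$, we have $Y=0$, and $\pr_tY$ is algebraic in $q$. Thus the normal components of the trace reversal of $\mathcal A(b)=E$ are the linearized constraints, with additional terms algebraic in $q$. Take data given by the linearization of \eqref{eq:deform}, with unchanged lapse and shift. Lemma~\ref{lem:right-inverse} solves these equations, and averaging makes the solution $z$-invariant. Choose the time derivatives of lapse and shift so that $V'=0$ on $S$. The constraints then give $\pr_tV'=0$ on $S$. The divergence identities give $\Box V'+\Ric(V')=0$, so $V'=0$ and $\mathcal A(b)=E$.
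\end{proof}

\section{Geometric optics on the Heisenberg nilmanifold}\label{sec:optics}

Let $\NN$ be the compact quotient of $\R^3$ by the maps
\[
  (X^1,X^2,X^3)\longmapsto(X^1+n_1,\ X^2+n_2,\ X^3-n_1X^2+n_3),\qquad n\in\Z^3.
\]
The coframe $dX^1,dX^2,dX^3+X^1dX^2$ descends to $\NN$. Its dual frame satisfies
\[
  D_1=\pr_{X^1},\qquad D_2=\pr_{X^2}-X^1\pr_{X^3},\qquad D_3=\pr_{X^3},\qquad[D_1,D_2]=-D_3.
\]
A \emph{profile} is a $z$-invariant tensor field $F$ on $\DD$ that depends smoothly on a point of $\NN$ and is independent of that point outside $\supp\rho$. We write $\langle F\rangle$ for its mean over $\NN$, set $F^\osc:=F-\langle F\rangle$, and let $\Pi F$ be $F$ minus its mean in $X^3$. For $\delta^{-1}\in\mathbb N$, we evaluate profiles at
\[
  X=(x^1/\delta,\ x^2/\delta,\ x^3/\delta^2).
\]
The resulting field has period $\delta^2$ in $z$. It converges weak-* to $\langle F\rangle$ as $\delta\to0$, as one sees by averaging first in $x^3$ and then in $x^1,x^2$. The connection $\nabla$ of an admissible metric $\fg$ acts on evaluated profiles as
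\begin{equation}\label{eq:total}
  \nabla+\delta^{-1}dx^A\otimes D_A+\delta^{-2}\theta\otimes D_3.
\end{equation}
Locally, one may compose the evaluation map with any Heisenberg translation without changing \eqref{eq:total}. Hence geometric identities hold at the level of profiles. Since $\theta$ is orthogonal to itself and to $dx^A$, the wave operator acts as $\delta^{-2}\Sc+O(\delta^{-1})$, where
\[
  \Sc:=(2\nabla_L+\dv L)D_3+\gamma^{AB}D_AD_B.
\]
For profiles, $O(\delta^j)$ refers to any fixed number of derivatives on $\DD\times\NN$.

\begin{lemma}\label{lem:schrodinger}
Let $B_1,B_2$ be endomorphism-valued profiles, and let $\langle F\rangle=0$. Given $\Pi k|_{t=0}$, there is a unique profile $k$ with $\langle k\rangle=0$ and
\[
  \bigl(\Sc k+B_1D_3k+(D_3B_2)k\bigr)^\osc=F.
\]
It depends smoothly on any parameters in the coefficients and data.
\end{lemma}

\begin{proof}
The equation is posed separately on each ray. Write its lower-order terms as $D_3(B_1k)+(D_3(B_2-B_1))k$ and average in $X^3$. This gives an equation for $(1-\Pi)k$ on the two-torus with the constant-coefficient elliptic operator $\gamma^{AB}D_AD_B$, whose right side involves only $F$ and undifferentiated $\Pi k$. Solve it and substitute the result. Since $D_3$ is invertible on the range of $\Pi$, the remaining equation is
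\[
  2L(\Pi k)+D_3^{-1}\gamma^{AB}D_AD_B\,\Pi k=\mathsf B\,\Pi k+F',
\]
where $\mathsf B$ is bounded for each of the norms $\sum_{j\leq m}\|D_{A_1}\cdots D_{A_j}k\|_{L^2(\NN)}$.

On each nonzero Fourier mode in $X^3$, the operators $D_3^{-1}(D_AD_B+D_BD_A)$ generate a multiple of the metaplectic representation \cite[Chapters~1 and~4]{Folland}. Thus the propagator of the left side is unitary. It conjugates $D_1,D_2$ to linear combinations of $D_1,D_2$ whose coefficients do not depend on the mode. It is therefore bounded in each of the norms above, which together define $C^\infty(\NN)$. Duhamel's formula gives existence and uniqueness. Derivatives with respect to $x^A$ or other parameters solve the same equation with smooth sources.
\end{proof}

For a metric $g$, let $V(g):=g^{\alpha\beta}(\Gamma(g)-\Gamma(\fg))_{\alpha\beta}$. The usual wave-gauge decomposition is
\begin{equation}\label{eq:deturck}
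\begin{gathered}
  \Ric_g=\EE(g)+\tfrac12\Lie_{V(g)}g,\\
  \EE(g)=-\tfrac12g^{\alpha\beta}\nabla_\alpha\nabla_\beta g+Q_g(\nabla g,\nabla g)+R(g).
\end{gathered}
\end{equation}
Here $Q_g$ is a sum of contractions with $g^{-1}$, and $R$ is algebraic in $g$, with $R(\fg)=\Ric_\fg$.

\begin{proposition}\label{prop:approx}
For every $N$, there are admissible metrics $\fg=g_0+O(\delta)$ and profiles $h=h_0+O(\delta)$ of mean zero such that $\tilde g:=\fg+\delta^2h$ and $\bar V:=\langle V(\tilde g)\rangle$ satisfy
\[
  \EE(\tilde g)+\tfrac12\Lie_{\bar V}\tilde g=O(\delta^N),\qquad V(\tilde g)-\bar V=O(\delta^N).
\]
Moreover, $h_0(L,\cdot)=0$ and $\langle|D_3h_0|_{g_0}^2\rangle=4\rho$.
\end{proposition}

\begin{proof}
\emph{Step 1: the oscillating part.} Fix an arbitrary admissible $\fg$. We choose $h=\sum_{i\leq N+3}\delta^ih_i$ of mean zero so that $F:=\EE(\tilde g)+\frac12\Lie_{\bar V}\tilde g$ satisfies
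\begin{equation}\label{eq:osc}
  F^\osc=O(\delta^{N+4}),\qquad\Pi V(\tilde g)|_{t=0}=O(\delta^{N+4}).
\end{equation}
The part of $V$ that is linear in $h$ has mean zero, so $\bar V=O(\delta^2)$.

Let $e^1,e^2$ be the orthonormalization of $dx^1,dx^2$. Fix a real $\Theta\in C^\infty(\NN)$ with $\Pi\Theta=\Theta$ and $\langle(D_3\Theta)^2\rangle=2$. Solve
\[
  \Sc a=0,\qquad a|_{t=0}=\sqrt\rho\,\Theta\,(e^1\otimes e^1-e^2\otimes e^2).
\]
Since $\nabla_LL=0$, uniqueness gives $a(L,\cdot)=0$ and $\tr a=0$. Pairing the equation with $D_3a$ and averaging gives $\dv(\langle|D_3a|^2\rangle L)=0$. Hence $\langle|D_3a|^2\rangle=4\rho[\fg]$. Set
\[
  h_0:=a+c\,\theta\otimes\theta,\qquad\Sc c=-\tfrac12(|D_3a|^2)^\osc,\qquad\Pi c|_{t=0}=0.
\]
Every contraction of $\theta$ with $\theta$ or $h_0$ vanishes, as does $\tr h_0$. It follows that
\[
  Q_\fg(\theta\otimes D_3h_0,\theta\otimes D_3h_0)=-\tfrac14|D_3a|^2\,\theta\otimes\theta,
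\]
where the constant is read off from plane waves in Rosen coordinates. Therefore $F=\Ric_\fg-\rho[\fg]\theta\otimes\theta+O(\delta)$ and $V=O(\delta)$.

For $i\geq1$, the terms containing $h_i$ in the coefficients of $\delta^i$ in $F$ and $V^\flat$ are, respectively,
\begin{gather*}
  -\tfrac12\Sc h_i+\tfrac12h_i(L,L)D_3^2h_0+2Q_\fg(\theta\otimes D_3h_0,\theta\otimes D_3h_i),\\
  D_3\bigl(h_i(L,\cdot)-\tfrac12\theta\tr h_i\bigr).
\end{gather*}
The other terms involve only earlier profiles. The map $k\mapsto\widehat k(L,\cdot)$ is onto, so we can choose $\Pi h_i|_{t=0}$ to meet the second condition in \eqref{eq:osc}. Lemma~\ref{lem:schrodinger} then meets the first. We obtain
\begin{equation}\label{eq:mean}
  \langle F\rangle=\Ric_\fg-\rho[\fg]\,\theta\otimes\theta+\delta\,\mathcal R(\delta,\fg),
\end{equation}
where $\mathcal R$ and the $h_i$ depend smoothly on $\delta$ and $\fg$.

\emph{Step 2: the gauge.} Now let $\fg=g_0+O(\delta)$ be polynomial in $\delta$, and suppose that $\langle F\rangle=\delta^jE+O(\delta^{j+1})$, with $1\leq j\leq N$. For $j=1$, we may take $\fg=g_0$. Put $U:=V^\osc$, so that $\Ric_{\tilde g}=F+\frac12\Lie_U\tilde g$. The Bianchi identity gives
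\[
  \Box_{\tilde g}U+\Ric_{\tilde g}(U)=-2\dv_{\tilde g}\widehat F=O(\delta^j).
\]
Suppose that $U=\delta^iU_i+O(\delta^{i+1})$, with $1\leq i\leq j+1$. The term $\Ric_{\tilde g}(U)$ is $O(\delta^{i-1})$. Since $h_0(L,L)=0$, the coefficient of $\delta^{i-2}$ is a homogeneous equation for $U_i$ of the type in Lemma~\ref{lem:schrodinger}. By \eqref{eq:osc}, $\Pi U_i|_{t=0}=0$, so $U_i=0$. Induction gives $U=O(\delta^{j+2})$. Consequently,
\[
  \Ric_{\tilde g}=\delta^j(E+\theta\otimes\psi+\psi\otimes\theta)+O(\delta^{j+1})
\]
for a profile $\psi$ of mean zero.

\emph{Step 3: the mean.} Let $Y$ be a $z$-invariant vector field compactly supported in the interior of $\DD$. The Bianchi identity gives
\[
  \int\widehat{\Ric}_{\tilde g}\cdot\Lie_Y\tilde g\,d\mathrm{vol}_{\tilde g}=0,\qquad\Lie_Y\tilde g=\Lie_Yg_0+\theta(Y)D_3h_0+O(\delta).
\]
Divide by $\delta^j$ and let $\delta\to0$. Terms with one oscillating factor have mean zero. The term containing both $\psi$ and $D_3h_0$ vanishes, since $h_0(L,\cdot)=0$ and $\tr h_0=0$. Hence $\int\widehat E\cdot\Lie_Yg_0\,d\mathrm{vol}_{g_0}=0$, that is, $\dv\widehat E=0$.

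Let $b$ be given by Lemma~\ref{lem:linear-dust}. By \eqref{eq:mean}, replacing $\fg$ with $\fg-\delta^jb$ makes $\langle F\rangle=O(\delta^{j+1})$. We repeat this until $j=N$, and Step~2 gives the bound for $V-\bar V$.
\end{proof}

\section{Proof of Theorem~\ref{thm:dust}}\label{sec:exact}

\subsection{Linear stability}

Fix $\fg$, $\bar V$, and $\tilde g$ from Proposition~\ref{prop:approx}, with $N\geq2$. Set
\[
  \FF(g):=\EE(g)+\tfrac12\Lie_{\bar V}g,
\]
and let $\LL$ be the linearization of $\FF$ at $\tilde g$. Write $\|\cdot\|$ for the $L^2$-norm on a slice. The operator $\LL$ has a potential of size $\delta^{-2}$, so the direct energy estimate allows exponential growth in $\delta^{-1}$. The following lemma excludes this growth.

\begin{lemma}\label{lem:stability}
If $k$ has period $\delta^2$ in $z$, then
\[
  \|\pr^{\leq1}k(t)\|\leq C\delta^{-2}\Bigl(\|\pr^{\leq1}k(0)\|+\int_0^t\|\LL k\|\,ds\Bigr),
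\]
where $C$ is independent of $\delta$.
\end{lemma}

\begin{proof}
Let $\tilde\Box:=\tilde g^{\alpha\beta}\pr_\alpha\pr_\beta$ act componentwise. Since $\pr\tilde g=O(1)$, equations \eqref{eq:total} and \eqref{eq:deturck} give, for any symmetric tensor $q$,
\begin{equation}\label{eq:Lq}
  \LL q=-\tfrac12\tilde\Box q+\tfrac12\delta^{-2}q(L,L)D_3^2h+\delta^{-1}q(L,\nabla x^A)D_AD_3h+O(|\pr^{\leq1}q|).
\end{equation}

We differentiate the profile equation $\FF(\tilde g)=O(\delta^N)$. The field $D_3$ commutes with \eqref{eq:total}, so $\LL(D_3h)=O(1)$. The commutators of $D_1$ and $D_2$ with \eqref{eq:total} are $-\delta^{-1}dx^2\otimes D_3$ and $\delta^{-1}dx^1\otimes D_3$. Since $\tilde g^{-1}(dx^A,\theta)=O(\delta^2)$, it follows that
\[
  \LL(\delta D_Bh)=\delta^{-1}\Omega_B^AD_AD_3h+O(1),
\]
where the entries of $\Omega$ are, up to sign, entries of $\gamma$. For scalar functions $\varphi$ and $\xi^A$, the Leibniz rule now gives
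\begin{align}
  \LL(\varphi D_3h)={}&-\delta^{-2}(L\varphi)D_3^2h-\delta^{-1}d\varphi(\nabla x^A)D_AD_3h+O(|\pr^{\leq2}\varphi|),\label{eq:Lphi}\\
  \LL(\delta\xi^AD_Ah)={}&-\delta^{-1}(L\xi^A-\Omega^A_B\xi^B)D_AD_3h+O(|\pr^{\leq1}\xi|+\delta|\pr^2\xi|).\label{eq:Lxi}
\end{align}

Let $\zeta(x^1,x^2)$ now equal $1$ on $\supp\rho$ and be supported inside the smaller tubes. Let $J_s$ denote averaging in $x^3$ followed by mollification at scale $s$ in $(x^1,x^2)$. For $\delta^2$-periodic functions and $s\geq\delta^2$, the Poincar\'e inequality gives
\begin{equation}\label{eq:poincare}
  \|f-J_sf\|\leq Cs\|\pr f\|.
\end{equation}
Given $q$, solve with zero initial data
\[
  2L\varphi=J_{\delta^2}\bigl(\zeta q(L,L)\bigr),\qquad L\xi^A-\Omega^A_B\xi^B=J_\delta\bigl(\zeta q(L,\nabla x^A)-d\varphi(\nabla x^A)\bigr),
\]
and set $\mathsf Mq:=\varphi D_3h+\delta\xi^AD_Ah$. For fixed $\delta$, this is a Volterra operator that is smoothing in space. Thus $k=q+\mathsf Mq$ for a unique $\delta^2$-periodic $q$, and $\|\pr^{\leq1}q(0)\|\leq C\|\pr^{\leq1}k(0)\|$. Put
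\[
  \mathsf E(t):=\sup_{s\leq t}\|\pr^{\leq1}q(s)\|+\int_0^t\|\tilde\Box q\|\,ds.
\]

We claim that
\begin{equation}\label{eq:modulation}
  \|\pr^{\leq2}\varphi\|+\|\pr^{\leq1}\xi\|+\delta\|\pr^2\xi\|\leq C\mathsf E(t).
\end{equation}
Normalize $\Box_\fg$ and $\tilde\Box$ so that $\pr_t^2$ has coefficient $-1$. Up to bounded first-order terms, their difference is $\pr_i(e^{i\alpha}\pr_\alpha\,\cdot\,)$, where $i$ is spatial and $e^{i\alpha}=O(\delta^2)$. The operator $\delta^2J_{\delta^2}\pr_i$ is bounded on $L^2$. By Friedrichs' lemma, the commutator of $J_{\delta^2}$ with the normalized $\Box_\fg$ is controlled by first derivatives. Therefore
\[
  \|\Box_\fg J_{\delta^2}(\zeta q(L,L))\|\leq C\bigl(\|\tilde\Box q\|+\|\pr^{\leq1}q\|\bigr).
\]
Lemma~\ref{lem:gain} gives the bound for $\varphi$. The bounds for $\xi$ follow from its transport equation, since a second spatial derivative can be placed on $J_\delta$ at the cost of $\delta^{-1}$. This proves \eqref{eq:modulation}.

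Add \eqref{eq:Lq}, \eqref{eq:Lphi}, and \eqref{eq:Lxi}. The singular terms cancel up to mollification errors, which \eqref{eq:poincare} and \eqref{eq:modulation} bound by $C\mathsf E$. Hence
\[
  \|\tilde\Box q\|\leq C(\|\LL k\|+\mathsf E).
\]
The coefficients of $\tilde\Box$ are uniformly Lipschitz, and the lateral boundary is spacelike. The energy estimate and Gr\"onwall's inequality give $\mathsf E(t)\leq C(\|\pr^{\leq1}k(0)\|+\int_0^t\|\LL k\|)$. Finally, \eqref{eq:modulation} gives $\|\pr^{\leq1}k\|\leq C\delta^{-2}\mathsf E$.
\end{proof}

\subsection{The exact solution}

\begin{proof}[Proof of Theorem~\ref{thm:dust}]
Take $N$ to be a large absolute constant. Exponents denoted by $C$ below do not depend on $N$.

The data induced by $\tilde g$ on $S$ satisfy the constraints up to $O(\delta^{N-C})$. Their components $\bar g$, $\pr\bar g$, and $\pi$ are bounded profiles. Thus Lemma~\ref{lem:right-inverse} applies to the linearization of the constraints along \eqref{eq:deform}. By averaging, the right inverse may be taken to preserve $\delta^2$-periodicity. The nonlinear terms are at most quadratic in $\pr(v,\Xi)$, so they define uniformly smooth maps $H^2\to L^2$. A contraction argument and elliptic regularity give smooth, $\delta^2$-periodic vacuum data within $O(\delta^{N-C})$ of those of $\tilde g$ in $H^8\times H^7$.

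Keep the lapse and shift of $\tilde g$, and choose their time derivatives so that $V(g)=\bar V$ on $S$. Solve the quasilinear wave system $\FF(g)=0$ with these data. The difference $k:=g-\tilde g$ is $\delta^2$-periodic by uniqueness. Assume, on some time interval, that
\begin{equation}\label{eq:bootstrap}
  \|\pr^{\leq1}k\|\leq\delta^{N/2},\qquad\|\pr^{\leq1}k\|_{L^\infty}\leq\delta.
\end{equation}
Then $\pr g$ is uniformly bounded, and the standard tame energy estimate gives $\|\pr^{\leq1}g\|_{H^6}\leq C\delta^{-12}$. The same bound holds for $\tilde g$. Interpolation gives $\|\pr^{\leq1}k\|_{H^3}\leq C\delta^{N/4-6}$. Using the equation for $\pr_t^2k$, we obtain $\|\pr^{\leq2}k\|_{L^\infty}\leq\delta^{N/4-C}$. Taylor expansion of $\FF$ now gives
\[
  \|\LL k\|\leq\delta^{N-C}+C\delta^{-2}\|\pr^{\leq2}k\|_{L^\infty}\|\pr^{\leq1}k\|\leq\delta^{3N/4-C}.
\]
By Lemma~\ref{lem:stability}, both bounds in \eqref{eq:bootstrap} improve. Hence $g$ exists and is smooth on all of $\DD$. By \eqref{eq:deturck}, $\Ric_g=\frac12\Lie_{V(g)-\bar V}g$. The field $V(g)-\bar V$ has zero Cauchy data, by the constraints, and solves a homogeneous wave equation, by the Bianchi identity. Thus $\Ric_g=0$.

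To obtain \eqref{eq:energy}, we remove the pure gauge part of $h_0$. Since $h_0(L,\cdot)=0$, we can write
\[
  \Pi h_0=a_0+\theta\otimes\psi+\psi\otimes\theta,
\]
where $a_0$ annihilates $L$ and $\nabla t$, and $\Pi\psi=\psi$. Let $\Psi_\delta$ be the identity minus $\delta^4(D_3^{-1}\psi)^\sharp$, in the coordinates $(t,x,y,z)$. This is an embedding near $K$, and we set $g_\delta:=\Psi_\delta^*g$. By \eqref{eq:total} and \eqref{eq:bootstrap},
\[
  g_\delta=g_0+O(\delta),\qquad\pr(g_\delta-g_0)=\theta\otimes D_3a_0+O(\delta).
\]
Because $a_0$ annihilates $\nabla t$, the Euclidean norm of $D_3a_0$ is comparable to $|D_3a_0|_{g_0}=|D_3h_0|_{g_0}$, with a constant of the type stated in the theorem. Now $\langle|D_3h_0|_{g_0}^2\rangle=4\rho$ gives \eqref{eq:energy}.

Finally, $N$ is absolute, and each of the finitely many steps in Sections~\ref{sec:linear} and~\ref{sec:optics} uses a fixed number of derivatives. Thus $g_0$ need only be of class $C^{k_0}$ for an absolute $k_0$. In that case, before solving the constraints, replace $\fg$, $\bar V$, and $\tilde g$ by smooth fields with the same $z$-period that are $\delta^N$-close to them in $C^{10}$. Do the same with $\Psi_\delta$. This changes $\LL k$ by at most $\delta^{N-C}|\pr^{\leq2}k|$, which the bootstrap argument absorbs. The resulting metrics $g_\delta$ are smooth.
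\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $g$ be the metric of Section~\ref{sec:limit}, and set $J:=(T/3,2T/3)$, where $T=x_*/8$. Proposition~\ref{prop:beams}, with $k=k_0$, gives twisting dust spacetimes $g_\ell$. Apply Theorem~\ref{thm:dust} to $g_\ell$ on the compact set
\[
  K_\ell:=\overline J\times\overline I\times\R/\ell\Z\times\R/\Z.
\]
The constant in \eqref{eq:energy} is independent of $\ell$, because $g_\ell\to g$ uniformly. Also, $\int_{K_\ell}\rho_\ell|\theta_\ell|^2\leq C\ell$.

For fixed $\ell$, the vacuum metrics converge to $g_\ell$ uniformly and are bounded in $W^{1,\infty}$, so they converge in $C^{0,\alpha}$. We may therefore choose one of them, denoted by $\widehat g_\ell$, such that
\[
  \|\widehat g_\ell-g_\ell\|_{C^{0,\alpha}(K_\ell)}\leq\ell,\qquad\int_{K_\ell}|\pr(\widehat g_\ell-g_\ell)|^2\leq C\ell.
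\]
Lift $y$ and $z$ to $\R$. A compact subset of $M$ meets $O(\ell^{-1})$ period cells, so $\pr\widehat g_\ell$ is bounded in $L^2_{\mathrm{loc}}(M)$. Moreover, $\widehat g_\ell\to g$ in $C^{0,\alpha}(M)$, and hence $\pr\widehat g_\ell\rightharpoonup\pr g$ in $L^2_{\mathrm{loc}}(M)$. Set $g_i:=\widehat g_{1/i}$ for large $i$. The assertions about the limit are Proposition~\ref{prop:limit}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Alinhac} S.~Alinhac, \emph{Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels}, Comm. Partial Differential Equations \textbf{14} (1989), 173--230.

\bibitem{BMT} M.~Biroli, U.~Mosco, and N.~Tchou, \emph{Homogenization by the Heisenberg group}, Adv. Math. Sci. Appl. \textbf{7} (1997), 809--831.

\bibitem{Burnett} G.~A. Burnett, \emph{The high-frequency limit in general relativity}, J. Math. Phys. \textbf{30} (1989), 90--96.

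\bibitem{CB} Y.~Choquet-Bruhat, \emph{Construction de solutions radiatives approch\'ees des \'equations d'Einstein}, Comm. Math. Phys. \textbf{12} (1969), 16--35.

\bibitem{Folland} G.~B. Folland, \emph{Harmonic analysis in phase space}, Princeton University Press, 1989.

\bibitem{GT} D.~Gilbarg and N.~S. Trudinger, \emph{Elliptic partial differential equations of second order}, Springer, 2001.

\bibitem{GS} R.~T. Glassey and W.~A. Strauss, \emph{Singularity formation in a collisionless plasma could occur only at high velocities}, Arch. Rational Mech. Anal. \textbf{92} (1986), 59--90.

\bibitem{GW} S.~R. Green and R.~M. Wald, \emph{New framework for analyzing the effects of small scale inhomogeneities in cosmology}, Phys. Rev. D \textbf{83} (2011), 084020.

\bibitem{GTC} A.~Guerra and R.~Teixeira da Costa, \emph{Oscillations in wave map systems and homogenization of the Einstein equations in symmetry}, arXiv:2107.00942.

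\bibitem{Hormander} L.~H\"ormander, \emph{Linear partial differential operators}, Springer, 1963.

\bibitem{HLBackreaction} C.~Huneau and J.~Luk, \emph{High-frequency backreaction for the Einstein equations under polarized $\mathbb U(1)$-symmetry}, Duke Math. J. \textbf{167} (2018), 3315--3402.

\bibitem{HLTrilinear} C.~Huneau and J.~Luk, \emph{Trilinear compensated compactness and Burnett's conjecture in general relativity}, arXiv:1907.10743.

\bibitem{HLWave} C.~Huneau and J.~Luk, \emph{Burnett's conjecture in generalized wave coordinates}, arXiv:2403.03470.

\bibitem{HLSurvey} C.~Huneau and J.~Luk, \emph{High-frequency solutions to the Einstein equations}, arXiv:2404.07659.

\bibitem{LR} J.~Luk and I.~Rodnianski, \emph{High-frequency limits and null dust shell solutions in general relativity}, arXiv:2009.08968.

\bibitem{Ralston} J.~Ralston, \emph{Gaussian beams and the propagation of singularities}, Studies in partial differential equations, MAA Stud. Math. \textbf{23} (1982), 206--248.

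\bibitem{TEP} R.~C. Tolman, P.~Ehrenfest, and B.~Podolsky, \emph{On the gravitational field produced by light}, Phys. Rev. \textbf{37} (1931), 602--615.

\bibitem{TouatiOptics} A.~Touati, \emph{Geometric optics approximation for the Einstein vacuum equations}, arXiv:2206.12318.

\bibitem{TouatiReverse} A.~Touati, \emph{The reverse Burnett conjecture for null dusts}, arXiv:2402.17530.

\bibitem{Wan} J.~Wan, \emph{Scalar curvature flexibility in the Riemannian Burnett compactness class}, arXiv:2608.08707.

\bibitem{Wheeler} J.~A. Wheeler, \emph{Geons}, Phys. Rev. \textbf{97} (1955), 511--536.

\end{thebibliography}

\end{document}
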